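\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pr}[theo]{Property}
\newtheorem{defi}[theo]{Definition}
\def\R{\mathbb R}\def\C{\mathbb C}\def\P{\mathbb P}\def\E{\mathbb E}
\def\Tr{{\rm Tr}\,}\def\tr{{\rm tr}\,}\def\Im{{\rm Im}\,}
\def\K{{\cal K}}\def\B{{\cal B}}\def\D{{\cal D}}\def\Ea{{\cal E}}
\def\La{{\cal L}}\def\Na{{\cal N}}\def\Za{{\cal Z}}\def\Xa{{\cal X}}
\def\x{{\bf x}}\def\y{{\bf y}}\def\e{\varepsilon}\def\s{\sigma}
\def\prf{\noindent{\bf Proof. }}\def\qed{\hfill$\square$\medskip}

\title{All order asymptotics of matrix integrals with $AB$ interaction: the one-cut regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract:} We study the two-matrix model with $AB$ interaction, for symmetric or Hermitian matrices and general non-convex potentials. When the limiting spectral measures are one-cut and off-critical, we prove that the free energy and all cumulants of traces have asymptotic expansions to every order in $1/N$. The fluctuations are Gaussian, with an explicit covariance for the resolvents. The proof locates the zeros of a mixed resolvent. This shows that the spectral curve is a sphere and allows us to invert the linearised Schwinger--Dyson equations.

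\medskip
\noindent{\it Mathematics Subject Classification:} 60B20, 60F05, 60F10.

\section{Introduction}

The Ising model on random graphs is encoded by the integral
$$Z_N(V,W)=\int \exp\Big\{-\frac{\beta N}2\Tr\big(V(A)+W(B)-AB\big)\Big\}\,dA\,dB$$
over pairs of $N\times N$ real symmetric ($\beta=1$) or Hermitian ($\beta=2$) matrices. We write $\P$ for the associated Gibbs measure. A {\it potential} is a ${\cal C}^2$ function bounded below by $cx^4-C$ for some $c>0$. Polynomials of even degree at least four with positive leading coefficient are the main examples.

Guionnet \cite{Gu}, building on \cite{GZ} and on Matytsin's heuristics \cite{Ma}, proved that the spectral measures of $A$ and $B$ converge almost surely to a pair $(\mu_A,\mu_B)$, which she characterised by a strictly convex variational problem. That theorem gives no rate. It is presented in \cite{Gu} as a first step towards the full expansion of $\log Z_N$, which is the subject of this paper.

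For one matrix, the central limit theorem is due to Johansson \cite{Jo}. The full expansion is due to Ercolani and McLaughlin \cite{EM} near the Gaussian potential, and to Borot and Guionnet \cite{BG1} in the whole one-cut off-critical regime. For two matrices, Eynard \cite{Ey} and Chekhov, Eynard and Orantin \cite{CEO} computed the expansion as a formal series. As far as we know, rigorous results beyond the first order have been of two kinds.
\begin{itemize}
\item For convex or nearly quadratic potentials, expansions are proved in \cite{GM1,MS} and recently in \cite{JNP}, for much more general interactions. The non-convex results of \cite{GM2} are of first order.
\item For $\beta=2$ and an even quartic $W$, Riemann--Hilbert analysis gives fine asymptotics of the biorthogonal polynomials \cite{DK,DKM,DHL1,DHL2}. Breuer and Duits \cite{BD} showed that convergence of their recurrence coefficients implies a central limit theorem.
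\end{itemize}
We prove the two-matrix analogue of \cite{BG1}, with no condition of convexity, smallness, parity or degree.

The hypotheses involve only the first order limit. Let $\tr=N^{-1}\Tr$. For all potentials, $\tr Q(A,B)$ has a limit $\tau(Q)$ for every non-commutative polynomial $Q$ (Property \ref{first}). The $\tau(A^iB^j)$ are the moments of a probability measure $\mu_{AB}$ with marginals $\mu_A,\mu_B$. Let $G_A,G_B$ be the Stieltjes transforms of the marginals, with $G_A(x)\sim 1/x$, and set
$$H(x,y)=\int\frac{d\mu_{AB}(a,b)}{(x-a)(y-b)},\qquad F=1-H,\qquad Y=V'-G_A,\qquad X=W'-G_B .$$

\begin{defi}
The pair $(V,W)$ is {\em regular} if the following two conditions hold.

{\rm (R1)} The supports of $\mu_A,\mu_B$ are intervals $I=[a_-,a_+]$, $J=[b_-,b_+]$, near which $V$, respectively $W$, is real analytic. The density of $\mu_A$ is $M(x)\sqrt{(x-a_-)(a_+-x)}$ with $M$ analytic and positive on $I$, and likewise for $\mu_B$.

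{\rm (R2)} For $x\ge a_+$, $y\ge b_+$, let $y_*(x)=\min\{y\ge b_+:F(x,y)\ge0\}$ and $x_*(y)=\min\{x\ge a_+:F(x,y)\ge 0\}$. The function
$$\Phi(x,y)=\int_{a_+}^x\big(Y(s)-y_*(s)\big)ds+\int_{b_+}^y\big(X(t)-\max(x,x_*(t))\big)dt$$
is positive except at $(a_+,b_+)$. The same holds for the potentials $V(-x)$, $W(-y)$.
\end{defi}

Condition (R2) is the counterpart of the strict Euler--Lagrange inequality outside the support. The function $\Phi(x,y)$ measures the cost of extreme eigenvalues at $x$ and $y$. Let $\kappa$ denote joint cumulants, let $R(x)=(x-A)^{-1}$ and $S(y)=(y-B)^{-1}$, and put $Z_N^0=\int e^{-\beta N\Tr(A^2+B^2)/4}dA\,dB$.

\begin{theo}\label{main}
Let $\beta\in\{1,2\}$ and let $(V,W)$ be regular.

1) For every $\e>0$, the spectra of $A$ and $B$ lie within $\e$ of $I$ and $J$ with probability at least $1-e^{-cN}$.

2) For all non-commutative polynomials $Q_1,\dots,Q_k$ there are constants $c_j$ such that, for every $n$,
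$$\kappa(\Tr Q_1,\dots,\Tr Q_k)=N^{2-k}\Big(\sum_{j<n}c_jN^{-j}+O(N^{-n})\Big).$$

3) There are constants $F_j$ such that, for every $n$,
$$\frac1{N^2}\log\frac{Z_N(V,W)}{Z_N^0}=\sum_{j<n}F_jN^{-j}+O(N^{-n}).$$
If $\beta=2$, only even $j$ occur in 2) and 3).

4) The variables $\Tr Q-N\tau(Q)$ converge jointly to Gaussian variables, which are centred if $\beta=2$. There are conformal maps $z_A,z_B$ from $\hat\C\setminus I$ and $\hat\C\setminus J$ onto disjoint domains such that, for non-real arguments,
\begin{align*}
\kappa(\Tr R(x),\Tr R(\zeta))&\to\frac2\beta\Big(\frac{z_A'(x)z_A'(\zeta)}{(z_A(x)-z_A(\zeta))^2}-\frac1{(x-\zeta)^2}\Big),\\
\kappa(\Tr S(y),\Tr R(\zeta))&\to-\frac2\beta\,\frac{z_B'(y)z_A'(\zeta)}{(z_B(y)-z_A(\zeta))^2}.
\end{align*}
If $V,W$ are polynomials, $z_A^{-1}$ and $z_B^{-1}$ are Laurent polynomials.
\end{theo}

Property \ref{crit} allows one to check regularity without solving the variational problem. We apply it to the quartic model of Mehta \cite{Me}.

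\begin{theo}\label{quart}
Let $g>0$. Let $\lambda_g$ be the minimum of $1$ and the positive root of $2\lambda^2(1+2\lambda)=g$, and let $m_c(g)=(1-3\lambda_g)(g/\lambda_g+1-3\lambda_g^2)^{1/2}$. Then $V=W=gx^4/4+mx^2/2$ is regular for all $m>m_c(g)$.
\end{theo}
This model is convex only for $m\ge1$, whereas $m_c(g)<1$ for all $g$ and $m_c(g)=-2\sqrt{g-2}$ for $g\ge6$. Double wells are therefore covered.

We do not treat critical potentials or several cuts. With several cuts, a pure expansion in $1/N$ already fails for one matrix \cite{BG2}, and we have not obtained its oscillatory replacement here.

The hierarchy of loop equations that we use is that of \cite{Ey,CEO}, and the scheme for solving it is that of \cite{BG1}. Three further ingredients are needed. In Section \ref{curve} we deduce the topology of the spectral curve from the positivity of $\mu_{AB}$, and use it to invert the linearised equations. In Section \ref{appl} we connect every regular pair to a Gaussian one through regular pairs. In the Appendix we exclude outliers by an inequality for the gradient of spherical integrals.

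Throughout, $c$ and $C$ are positive constants independent of $N$, and $N$ is large. We write $\C^\pm$ for the open half-planes, $I_\e$ for the closed real $\e$-neighbourhood of $I$, and $Y_\pm$ for the boundary values of $Y$ from above and below. Objects obtained by exchanging the roles of $A$ and $B$ carry a tilde.

\section{Schwinger--Dyson equations and first order asymptotics}\label{sd}

The eigenvalues $a,b\in\R^N$ of $A,B$ have a density $p(a,b)$ proportional to
$$|\Delta(a)\Delta(b)|^\beta e^{-\frac{\beta N}2\sum(V(a_i)+W(b_i))}I_N(a,b),\qquad I_N(a,b)=\int e^{\frac{\beta N}2\Tr(D_aUD_bU^*)}dU .$$
Here $\Delta$ is the Vandermonde determinant, $D_a={\rm diag}(a)$, and $dU$ is the Haar measure on the orthogonal or unitary group. Note that $|\partial_{a_i}\log I_N|\le\frac{\beta N}2\max|b_j|$.

\begin{lem}\label{tail}
For all large $L$, $\P(\max(\|A\|,\|B\|)>L)\le e^{-cNL^4}$.
\end{lem}
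\prf Suppose that $a_1$ has the largest modulus among all $2N$ eigenvalues and that $|a_1|>L$. Write $a=(a_1,a')$. Use $|a_1-a_j|\le2|a_1|$, the bound on $\partial_{a_1}\log I_N$, and Jensen's inequality with $\frac12\int_{-1}^1\log|u-a_j|du\ge-1$. We get
$$p(a,b)\le e^{-\frac{\beta N}2(V(a_1)-Ca_1^2)}\int_{-1}^1p(u,a',b)\,du .$$
Integrate, and sum over the $2N$ choices of the extreme eigenvalue.\qed

Fix such an $L$ and put $\K=\{\|A\|,\|B\|\le L\}$. We use the following known result.

\begin{theo}[\cite{BAG,GZ,Gu}]\label{ldp}
Under $\P(\cdot|\K)$, the pair of spectral measures satisfies a large deviation principle of speed $N^2$, whose good rate function has a unique minimiser $(\mu_A,\mu_B)$.
\end{theo}
The principle follows from \cite{BAG} and \cite[Theorem 1.1]{GZ} by Laplace's method. Uniqueness is the strict convexity proved in \cite[Section 3.2.1]{Gu}. The potentials enter only through the linear term $\mu(V)+\nu(W)$, so they need not be polynomials. By Lemma \ref{tail}, the minimiser does not depend on $L$.

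Let $Q$ be a word in $A$, $B$ and their resolvents. Let $\partial Q=\sum Q'\otimes Q''$ be its non-commutative derivative in $A$, so that $\partial R=R\otimes R$. Put $Q^\natural=\sum (Q')^TQ''$ and
$$\D(Q)=\tr\otimes\tr(\partial Q)+\frac{2/\beta-1}{N}\,\tr Q^\natural-\tr\big(Q(V'(A)-B)\big).$$
Consider the complex vector field in the variable $A$ given by $\xi=Q$ if $\beta=2$ and $\xi=(Q+Q^T)/2$ if $\beta=1$. If $e^{-{\cal H}}$ is the density of $\P$, then
\begin{equation}\label{div}
{\rm div}\,\xi-\xi\cdot\nabla{\cal H}=\tfrac12\beta N^2\,\D(Q).
\end{equation}

\begin{lem}\label{defect}
Let $\K'$ be the event that the spectra lie in two given compact intervals that avoid the poles of $Q$. Then $\P(\K',|\D(Q)|>u)\le Ce^{-cN^2\min(u,u^2)}$.
\end{lem}
\prf Taking real and imaginary parts, we may assume that $\xi$ is a real vector field. On the convex set $\K'$ it is bounded in operator norm and Lipschitz in Hilbert--Schmidt norm, uniformly in $N$. For $|t|\le c$ the map $A\mapsto A+t\xi$ is therefore injective on $\K'$, with Jacobian at least $\exp(t\,{\rm div}\,\xi-Ct^2N^2)$. It increases ${\cal H}$ by at most $t\xi\cdot\nabla{\cal H}+Ct^2N^2$. Since the image has probability at most one, $\E[1_{\K'}e^{t\beta N^2\D(Q)/2}]\le e^{Ct^2N^2}$. Apply Markov's inequality.\qed

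\begin{pr}\label{first}
For every polynomial $Q$ there is a number $\tau(Q)$, depending continuously on the potentials, such that $\P(\K,|\tr Q-\tau(Q)|>\delta)\le e^{-c(\delta)N^2}$ for all $\delta>0$.
\end{pr}
\prf We argue by induction on the degree in $B$. Degree zero is Theorem \ref{ldp}. Any other word is cyclically equivalent to some $QB$. The definition of $\D(Q)$ expresses $\tr(QB)$ through $\D(Q)$ and traces of lower degree in $B$, once $V'$ is approximated uniformly on $[-L,L]$ by polynomials. So Lemma \ref{defect} gives the induction step. Changing the potentials by at most $\delta'$ on $[-L,L]$ changes $\P(\cdot|\K)$ by a factor at most $e^{4\delta'N^2}$, which gives the continuity.\qed

In particular, the probability measure $\hat\mu_{AB}$ defined by $\hat\mu_{AB}(f\otimes g)=\tr f(A)g(B)$ converges to $\mu_{AB}$ with the same bound. Taking $Q=R(x)S(y)$ in Lemma \ref{defect} gives
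\begin{equation}\label{loop}
\int\frac{V'(a)\,d\mu_{AB}(a,b)}{(x-a)(y-b)}=yH-G_A+G_AH .
\end{equation}
Expanding in $1/y$ shows that $\mu_A$ and $V$ determine $H$. If $V$ is holomorphic on a neighbourhood $\Na$ of $I$, then (\ref{loop}) says that
$$P(x,y):=(y-Y(x))F(x,y)=y-V'(x)+\int\frac{V'(x)-V'(a)}{(x-a)(y-b)}\,d\mu_{AB}(a,b)$$
is holomorphic on $\Na\times(\C\setminus J)$. Symmetrically, $\tilde P=(x-X(y))F$ is holomorphic on $(\C\setminus I)\times\tilde\Na$.

\section{Study of the spectral curve}\label{curve}

In this section we assume only (R1). Let $\Za=\{(x,y)\in(\C\setminus I)\times(\C\setminus J):F(x,y)=0\}$.

\begin{theo}\label{annulus}
The differential $dF$ does not vanish on $\Za$, and every point of $\Za$ is real or satisfies $\Im x\,\Im y<0$. The closure of $\Za$ is a compact annulus, bounded by the analytic curves $C_A=\{(x,Y_\pm(x)):x\in I\}$ and $C_B=\{(X_\pm(y),y):y\in J\}$.
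\end{theo}

\subsection{Behaviour near the supports}

By (R1), $Y=Y_0+\pi M\sqrt{(x-a_-)(x-a_+)}$ on $\Na\setminus I$, with $Y_0$ holomorphic on $\Na$ and real on $\R$. Let $Y^\sharp$ be the same expression with the opposite square root. Then $Y^\sharp_\pm=Y_\mp$, and $\Im Y_+=\pi\rho$, where $\rho$ is the density of $\mu_A$. The function
$$q(x,y)=(y-Y(x))(y-Y^\sharp(x))$$
is holomorphic on $\Na\times\C$. For $\Na$ small, $dq\ne0$ on $\{q=0\}$. This curve is an annular neighbourhood of $C_A$, which we call the {\it collar} of $C_A$.

\begin{lem}\label{near}
a) The function $k=P/q$ is holomorphic near $I\times(\C\setminus J)$. For each $x\in I$, $k(x,\cdot)$ is the Stieltjes transform of a probability measure on $J$, so it does not vanish.

b) The function $E=(x-X(y))(y-Y(x))F$ extends holomorphically near $I\times J$ and is negative on $I\times J$. Moreover,
\begin{equation}\label{edges}
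X(b_-)<a_-,\quad X(b_+)>a_+,\quad Y(a_-)<b_-,\quad Y(a_+)>b_+ .
\end{equation}
\end{lem}
\prf a) For large real $y$, the jump of $F=P/(y-Y)$ across $I$ is $2\pi i\rho P/q$. By Stieltjes inversion it also equals $2\pi i\rho(x)k_x(y)$ for almost every $x$, where $k_x$ is the Stieltjes transform of the conditional law of $b$ given $a=x$. Analytic continuation in $y$ and compactness of the set of laws on $J$ give $P(x,y)=q(x,y)k_x(y)$ for all $x\in I$ and $y\notin J$, for suitable laws. Thus $P$ vanishes on the real arcs $C_A\setminus\{y\in J\}$, and hence on the smooth curve $\{q=0\}$ near them. So $q$ divides $P$ there.

b) Since $E=(x-X)P=(y-Y)\tilde P$, the function $E$ is holomorphic on $(\Na\times\tilde\Na)\setminus(I\times J)$. By Hartogs' theorem it is holomorphic on $\Na\times\tilde\Na$. It is real at real points, and
\begin{equation}\label{E}
E(x,y)=(x-X(y))\,q(x,y)\,k(x,y),\qquad x\in I,\ y\in\tilde\Na\setminus J .
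\end{equation}
Let $x$ be interior to $I$, so that $q(x,\cdot)>0$ on $\R$. Let $y$ tend from above to an interior point of $J$. Since $\Im k\le0$ and $\Im X_+>0$, (\ref{E}) gives $E\le0$. Hence $E\le 0$ on $I\times J$. Next let $y\downarrow b_+$, where $k\ge1/(y-b_-)$. We get $x\le X(b_+)$, so $X(b_+)\ge a_+$.

Suppose that $X(b_+)=a_+$. By a) with the roles exchanged, $E$ vanishes on $C_B$ near $(a_+,b_+)$, and hence on the collar of $C_B$ there. So $E(X^\sharp(y),y)=0$ for $y$ slightly larger than $b_+$. But then $X^\sharp(y)$ is interior to $I$ and differs from $X(y)$, which contradicts (\ref{E}). The other inequalities in (\ref{edges}) follow by symmetry.

Consequently $q$ and $x-X_\pm(y)$ do not vanish on $I\times J$. Since $|k|$ is bounded below as $y\downarrow b_+$ or $y\uparrow b_-$, we have $E(x,b_\pm)\neq0$. A zero of $E(x,\cdot)\le0$ at an interior point $y_0$ would be at least double, so (\ref{E}) would give $k(x,y_0+i\eta)=O(\eta^2)$. This is impossible, because the Stieltjes transform of a probability measure on $J$ satisfies $|\Im k(x,y_0+i\eta)|\ge c\eta$.\qed

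We therefore have the local formulas
\begin{equation}\label{local}
F=(y-Y^\sharp(x))k,\qquad F=(x-X^\sharp(y))\tilde k,\qquad F=\frac{E}{(x-X(y))(y-Y(x))},
\end{equation}
valid near $I\times(\C\setminus J)$, $(\C\setminus I)\times J$ and $I\times J$ respectively. They show that $F$ extends continuously to the closure of each product of half-planes. Also $F\to1$ uniformly as $|x|\to\infty$ or $|y|\to\infty$.

We shrink $\Na$ and $\tilde\Na$ so that the following properties and their symmetric versions hold:
\begin{itemize}
\item $Y$ and $Y^\sharp$ map $\Na\setminus I$ outside $\tilde\Na$;
\item $F(x,Y(x))\ne0$ for $x\in\Na\setminus I$;
\item $\Za\cap\{x\in\Na\}=\{(x,Y^\sharp(x)):x\in\Na\setminus I\}$.
\end{itemize}
Then $\overline\Za=\Za\cup C_A\cup C_B$ is compact.

\subsection{Proof of Theorem \ref{annulus}}

We count the zeros of $F$ on complex lines. The lines we use are the characteristics of Matytsin's complex Burgers equation \cite{Ma}, and the count is in the spirit of Kenyon and Okounkov \cite{KO}.

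{\it No zeros in $\C^+\times\C^+$.} Fix $x\in\C^+$. For real $y\notin J$, the definition of $H$ gives $\Im F(x,y)\neq0$. For $y\in J$, the value $F(x,y+i0)=(x-X_-(y))\tilde k$ is the product of a point of $\C^+$ and a point of $\C^-$. So the boundary values of $F(x,\cdot)$ avoid $(-\infty,0]$, and the argument principle excludes zeros in $\C^+$. With the symmetric and conjugate statements, every non-real point of $\Za$ has $\Im x\,\Im y<0$.

{\it Real zeros.} We have $F>1$ when $x$ and $y$ lie on opposite sides of their intervals. On $\{x>a_+,y>b_+\}$, both partial derivatives of $F$ are positive, and $F(x,b_+)=(x-X(b_+))\tilde k$ with $\tilde k>0$. So the zeros in this quadrant form one open arc, the graph of $y_*$ over $(a_+,X(b_+))$. The opposite quadrant contains one more arc.

{\it Zeros in $\C^+\times\C^-$.} This set is the disjoint union of the half-lines
$$\ell_{u,t}=\{(u+tf,\;u-(1-t)f):f\in\C^+\},\qquad u\in\R,\ 0<t<1 .$$
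The boundary of $\ell_{u,t}$ is the real line $(1-t)x+ty=u$. On $\R^2$ put $F_0(x,y)=F(x+i0,y-i0)$, and let
$$N_+=\{x\ge a_+,\ y\ge b_+,\ F_0\ge0\},\qquad N_-=\{x\le a_-,\ y\le b_-,\ F_0\ge0\}.$$

Suppose first that the real line meets $N_+\cup N_-$, at a point $(x_0,y_0)$. Shift $f$ so that this point is $f=0$. Partial fractions give
$$H=\int\frac{dm(s)}{1-sf}$$
on $\ell_{u,t}$, where $m$ is a positive measure on $\R\setminus\{0\}$ of mass $|m|=H(x_0,y_0)\in(0,1]$. Then
$$\frac Ff=\frac{1-|m|}f-\int\frac{s\,dm(s)}{1-sf}$$
has negative imaginary part. So $F$ has no zero on $\ell_{u,t}$.

Next we construct a continuous argument $\theta$ of $F_0$ on $\R^2\setminus(N_+\cup N_-)$. The lines $x=a_\pm$, $y=b_\pm$ cut the plane into the rectangle $I\times J$, four half-strips and four quadrants. By (\ref{local}), $\Im F_0>0$ inside the north and west strips, and $\Im F_0<0$ inside the south and east strips. Take $\theta\in[0,\pi]$ on the former and $\theta\in[\pi,2\pi]$ on the latter. Take $\theta=0$ on the north-west quadrant, $\theta=2\pi$ on the south-east quadrant, and $\theta=\pi$ on what remains of the other two. On the rectangle, where $E<0$, take
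$$\theta=2\pi-\arg(x-X_-(y))-\arg(Y_+(x)-y),$$
with both arguments in $[0,\pi]$. By (\ref{edges}) these definitions agree on common sides.

A real line of our family runs from the north-west to the south-east quadrant as $f$ increases. If it avoids $N_+\cup N_-$, then $\theta$ increases by $2\pi$ along it. So $F$ has exactly one zero on $\ell_{u,t}$, and this zero is simple.

The set $N_+$ is stable under increasing the coordinates, and $N_-$ under decreasing them. The lines avoiding both are therefore those with
$$\max_{N_-}\big((1-t)x+ty\big)<u<\min_{N_+}\big((1-t)x+ty\big).$$
These $(u,t)$ form a non-empty convex open set, to which $\Za\cap(\C^+\times\C^-)$ is homeomorphic.

{\it Conclusion.} We have seen that $dF\ne0$ on $\Za$, and that $\Za$ is the disjoint union of two open discs and two open arcs. Each arc lies in the closure of both discs. So $\overline\Za$ is a connected compact orientable surface with two boundary circles and Euler characteristic $2-2=0$. It is an annulus.\qed

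Glue the disc $\hat\C\setminus I$ to the collar of $C_A$ by $x\mapsto(x,Y(x))$. Glue $\hat\C\setminus J$ to the collar of $C_B$ by $y\mapsto(X(y),y)$. Together with $\Za$, this gives a compact Riemann surface $\Xa$ of genus zero. We call the two discs the $A$-sheet and the $B$-sheet.

Choose a global coordinate $z$ on $\Xa$, equal to $\infty$ and $0$ at the points at infinity of these two sheets. Its restrictions to the sheets are the maps $z_A,z_B$ of Theorem \ref{main}. For polynomial potentials, $x$ and $y$ extend meromorphically to $\Xa$ with no other poles, so they are Laurent polynomials in $z$.

\subsection{The linearised equations}\label{lin}

Let $\Gamma_\s$ be the ellipse $\frac{a_++a_-}2+\frac{a_+-a_-}2\cosh(\s+i\R)$, and define $\tilde\Gamma_\s$ similarly. Fix $\s_0$ such that $\Gamma_{\s_0},\tilde\Gamma_{\s_0}$ and their interiors lie in $\Na,\tilde\Na$.

For $\s\le\s_0$, let $\B_\s$ be the space of functions $h(x,y)$ that are holomorphic outside these ellipses, continuous up to them, and zero when $x=\infty$ or $y=\infty$. It carries the supremum norm $\|\cdot\|_\s$. Put $g_h(x)=\lim_{y\to\infty}yh$ and $\tilde g_h(y)=\lim_{x\to\infty}xh$. Let $\B_\s^0$ be the subspace on which $xyh\to0$ at infinity. Define
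$$\Ea_1(h)=\frac1{2\pi i}\oint_{\Gamma_\s}\frac{V'(s)h(s,y)}{x-s}\,ds-(yh-g_h)-g_hh .$$
Define $\Ea_2$ symmetrically and put $\Ea=(\Ea_1,\Ea_2)$. Equation (\ref{loop}) and its symmetric version read $\Ea(H)=0$. If $\La$ is the differential of $\Ea$ at $H$, then
\begin{equation}\label{quad}
\Ea(H+h)=\La h-(g_hh,\ \tilde g_hh).
\end{equation}

For $x$ between $\Gamma_\s$ and $\Gamma_{\s_0}$, the integral in $\Ea_1$ equals $V'h-U_h$, where
$$U_h(x,y)=\frac1{2\pi i}\oint_{\Gamma_{\s_0}}\frac{V'(s)h(s,y)}{s-x}\,ds$$
is holomorphic for $x$ inside $\Gamma_{\s_0}$. So $\La$ is bounded on $\B_\s$ for $\s<\s_0$, and for such $x$
\begin{equation}\label{star}
(y-Y(x))h=g_h(x)F-U_h-\La_1h .
\end{equation}
Similarly, $\Ea_1(h)=0$ if and only if $(y-V'+g_h)(1-h)$ extends holomorphically to $x$ inside $\Gamma_{\s_0}$.

\begin{theo}\label{stab}
Let $0<\s_1<\s_2<\s_0$. There is $C$ such that $\|h\|_\s\le C\|\La h\|_\s$ for all $\s\in[\s_1,\s_2]$ and $h\in\B^0_\s$.
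\end{theo}
\prf {\it Injectivity.} Let $h\in\B^0_\s$ satisfy $\La h=0$. Define a differential $\omega$ on $\Xa$ by
$$-g_h\,dx,\qquad-\frac{U_h\,dx}{P_y},\qquad\frac{h\,dx}{F_y}=-\frac{h\,dy}{F_x},\qquad\frac{\tilde U_h\,dy}{\tilde P_x},\qquad\tilde g_h\,dy .$$
We use these formulas, in order, on the following five sets, which cover $\Xa$:
\begin{itemize}
\item the $A$-sheet outside $\Gamma_\s$;
\item the collar of $C_A$, with $x$ inside $\Gamma_{\s_0}$;
\item the part of $\Za$ outside $\Gamma_\s$ and $\tilde\Gamma_\s$;
\item the collar of $C_B$, with $y$ inside $\tilde\Gamma_{\s_0}$;
\item the $B$-sheet outside $\tilde\Gamma_\s$.
\end{itemize}
The formulas agree on overlaps, by (\ref{star}). On $y=Y(x)$ we have $P_y=F$ and $U_h=g_hF$. On $y=Y^\sharp(x)$ we have $P_y=(y-Y)F_y$ and $U_h=-(y-Y)h$. The other collar is symmetric.

Each formula is holomorphic. Indeed $dP$, $dF$ and $d\tilde P$ do not vanish on the corresponding curves, and $g_h,\tilde g_h$ vanish to second order at infinity. Since $\Xa$ is a sphere, $\omega=0$, and so $g_h=0$. For large $y$, (\ref{star}) now reads $h/F=-U_h/P$. Thus $h/F$ extends to an entire function of $x$ that vanishes at infinity. Hence $h=0$.

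{\it Estimate.} Put $\Lambda=\|h\|_{\s_0}+\|\La h\|_\s$. Setting $y=Y(x)$ in (\ref{star}), with $x\in\Gamma_\s$, gives $|g_h|\le C\Lambda$. Symmetrically $|\tilde g_h|\le C\Lambda$. The symmetric version of (\ref{star}) then bounds $|h|$ by $C\Lambda$ on $\Gamma_{\s_0}\times\tilde\Gamma_\s$, because $x-X(y)$ does not vanish there. This bounds $U_h$ on $\Gamma_\s\times\tilde\Gamma_\s$, and (\ref{star}) gives
$$\|h\|_\s\le C\big(\|h\|_{\s_0}+\|\La h\|_\s\big),\qquad \s\in[\s_1,\s_2].$$
The restriction map $\B_{\s_2}\to\B_{\s_0}$ is compact by Montel's theorem. With injectivity, this yields $\|h\|_{\s_2}\le C\|\La h\|_{\s_2}$. Finally $\|h\|_{\s_0}\le\|h\|_{\s_2}\le C\|\La h\|_{\s_2}\le C\|\La h\|_\s$.\qed

\section{Applications to matrix integrals}\label{appl}

Let $(V,W)$ be regular. Call a pair of potentials {\it nearby} if it obeys a common lower bound $cx^4-C$, is close enough to $(V,W)$ in ${\cal C}^2([-L-1,L+1])$, and is holomorphic and close enough to $(V,W)$ on $\Na$ and $\tilde\Na$. A nearby pair is not assumed to be regular. Let $\K_\e$ be the event that the spectra lie in $I_\e$ and $J_\e$.

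\begin{theo}\label{conf}
For every $\e>0$ we have $\P(\K_\e^c)\le e^{-cN}$, uniformly over nearby pairs. The required closeness depends on $\e$.
\end{theo}
This contains Theorem \ref{main}.1). The proof is in the Appendix.

\subsection{Expansion of the cumulants}\label{cum}

Fix $\s_1<\s_2<\s_0$, and take $\e$ such that $I_\e,J_\e$ lie inside $\Gamma_{\s_1},\tilde\Gamma_{\s_1}$. By Theorem \ref{conf} and Property \ref{first}, the limit $H$ of a nearby pair is close in $\B_{\s_1}$ to that of $(V,W)$. Its operator $\La$ is then close in norm to the original one, so Theorem \ref{stab} holds for it too. Everything in this subsection is therefore uniform over nearby pairs.

We work under $\P(\cdot|\K_\e)$. By Lemma \ref{tail} and Theorem \ref{conf}, this changes cumulants of polynomials, or of resolvents at non-real points, by $O(e^{-cN})$. Estimates are uniform on compact subsets of the exteriors of $\Gamma_{\s_1},\tilde\Gamma_{\s_1}$ in $\hat\C$. By Cauchy's formula they can be differentiated.

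{\it A priori bound.} Let $\hat H=\tr R(x)S(y)$. Then
\begin{equation}\label{DRS}
\D(RS)=-\Ea_1(\hat H)-\frac{2/\beta-1}N\,\partial_x\hat H .
\end{equation}
By Lemma \ref{defect} and Cauchy's formula, $\|\Ea(\hat H)\|_\s=O(1/N)$ in every $L^p$. By (\ref{quad}) and Theorem \ref{stab}, the function $h=\hat H-H\in\B^0_\s$ satisfies
$$\|h\|_\s\le C\|\Ea(\hat H)\|_\s+C\|h\|_\s^2 .$$
By Property \ref{first}, $C\|h\|_\s\le1/2$ outside an event of probability $e^{-cN^2}$. Hence
\begin{equation}\label{apriori}
\|\hat H-H\|_\s=O(1/N)\quad\text{in every }L^p .
\end{equation}

{\it The hierarchy.} Let $\Theta_j$, $j\in K$, be traces of words. Integrate (\ref{div}) by parts against products of the $\Theta_j$, with a smooth cut-off equal to $1$ on $\K_{\e/2}$ and to $0$ outside $\K_\e$. Passing to cumulants, we obtain
\begin{equation}\label{ibp}
\kappa(\D(Q),\Theta_K)=-\frac2{\beta N^2}\sum_{j\in K}\kappa(\xi\cdot\nabla\Theta_j,\Theta_{K\setminus j})+O(e^{-cN}).
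\end{equation}
We also use the identity
\begin{equation}\label{prod}
\kappa(UU',\Theta_K)=\kappa(U,U',\Theta_K)+\sum_{T\subset K}\kappa(U,\Theta_T)\,\kappa(U',\Theta_{K\setminus T}).
\end{equation}

Take $\Theta_j=\Tr R(\zeta_j)$ for $j$ in a subset $K_A$ of $K$, and $\Theta_j=\Tr S(\zeta_j)$ otherwise. Put $k=|K|$ and $H_K=N^k\kappa(\hat H,\Theta_K)$. Put $h_K=H_K$ for $K\ne\emptyset$, and $h_\emptyset=H_\emptyset-H$. All the $h_K$ lie in $\B^0_\s$. Combining (\ref{quad}), (\ref{DRS}), (\ref{ibp}) and (\ref{prod}) gives
\begin{align}
\La_1h_K={}&N^{-2}h_{K\cup\{x\}}+\sum_{T\subset K}g_{h_T}h_{K\setminus T}-\frac{2/\beta-1}N\,\partial_xH_K\nonumber\\
&+\frac2\beta\sum_{j\in K_A}\partial_{\zeta_j}\frac{H_{K\setminus j}(x,y)-H_{K\setminus j}(\zeta_j,y)}{x-\zeta_j}+O(e^{-cN}).\label{hier}
\end{align}
Here $K\cup\{x\}$ means that $\Tr R(x)$ is added to the list. There is a symmetric equation for $\La_2h_K$.

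{\it Boundedness.} By (\ref{apriori}), $h_\emptyset=O(1/N)$, and $h_K=O(N^{k-1})$ for $k\ge1$. Suppose that $h_K=O(N^{(k-m)_+})$ for all $K$ and some $m\ge1$. Then every term on the right of (\ref{hier}) is $O(N^{(k-m-1)_+})$. For the products with $0<|T|<k$ this follows from $(|T|-m)_++(k-|T|-m)_+\le(k-m-1)_+$. Theorem \ref{stab} then replaces $m$ by $m+1$. Hence all the $h_K$ are bounded.

{\it Expansion.} Suppose that all the $h_K$ have expansions with error $O(N^{-n})$. We improve the error to $O(N^{-n-1})$ by induction on $k$, starting with $K=\emptyset$. Each term on the right of (\ref{hier}) either involves only smaller lists, or carries a factor $N^{-1}$, $N^{-2}$, $h_\emptyset$ or $g_{h_\emptyset}$. So $\La h_K$ has an expansion with error $O(N^{-n-1})$. By Theorem \ref{stab}, $\La$ has closed range and a bounded inverse on its range, so $h_K$ has such an expansion too. If $\beta=2$, the term in $N^{-1}$ is absent and $h_\emptyset=O(N^{-2})$. The induction then runs in powers of $N^{-2}$.

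Letting $x$ or $y$ tend to infinity and using Cauchy's formula, we obtain Theorem \ref{main}.2) for traces of analytic functions of $A$ or of $B$.

For words in $B$ and resolvents of $A$, we use induction on the total degree in $B$ of $Q_1,\dots,Q_k$. Say that $Q_1=QB$. Solve the definition of $\D(Q)$ for $\tr(QB)$, and apply (\ref{ibp}) and (\ref{prod}). Up to $O(e^{-cN})$, this writes $N^{k-2}\kappa(\Tr Q_1,\dots,\Tr Q_k)$ as a polynomial in $N^{-2}$, in $(2/\beta-1)N^{-1}$, and in similarly normalised cumulants of lower total degree. Polynomials in $A$, and $V'(A)$, are contour integrals of resolvents. This proves Theorem \ref{main}.2).

\subsection{Gaussian fluctuations}

By 2), the cumulants of $\Tr Q-N\tau(Q)$ of order one and two converge, and the higher ones tend to zero. If $\beta=2$ the mean is $O(1/N)$. It remains to compute the covariance.

Take the single variable $\Theta_1=\Tr R(\zeta)$, with $\zeta$ outside $\Gamma_{\s_0}$; recall that $\s_0$ can be taken arbitrarily small. Let $h=\lim h_{\{1\}}$ and $v(x)=\frac2\beta(x-\zeta)^{-2}$. By (\ref{hier}), $\La_2h=0$, and $\La_1h-vH$ is holomorphic for $x$ inside $\Gamma_{\s_0}$. Therefore (\ref{star}) takes the form
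$$(y-Y)h=(g_h+v)F-U,$$
with $U$ holomorphic there. The construction in the proof of Theorem \ref{stab} now gives a differential on $\Xa$ equal to $-(g_h+v)dx$ on the $A$-sheet and to $\tilde g_h\,dy$ on the $B$-sheet. Its only pole is the double pole of $v$. So it equals
$$-\frac2\beta\,\frac{z_A'(\zeta)\,dz}{(z-z_A(\zeta))^2}.$$
Reading off $g_h$ and $\tilde g_h$ proves Theorem \ref{main}.4).

\subsection{Parametrisation of the regular pairs}

Call $(\x,\y)$ an {\it admissible pair} on the annulus $\{r\le|w|\le1\}$ if the following hold:
\begin{itemize}
\item $\x$ and $\y$ are holomorphic near the annulus and real on the real axis;
\item $\x$ is real on $|w|=1$, and $\Im\x/\Im w<0$ for $r\le|w|<1$;
\item $\y$ is real on $|w|=r$, and $\Im\y/\Im w>0$ for $r<|w|\le1$;
\item $\frac1{2\pi i}\oint\x\,d\y=1$.
\end{itemize}
On the real axis the quotients are read as $\x'$ and $\y'$. The first three conditions are convex.

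By reflection, $\x=\psi(w+1/w)$ near $|w|=1$, with $\psi$ holomorphic near $[-2,2]$. The sign condition forces $\psi'>0$ on $[-2,2]$. Put $I=\psi([-2,2])$. For $x\notin I$ close to $I$, put $Y(x)=\y(w)$, where $\x(w)=x$ and $|w|>1$. The density $\pi^{-1}\Im Y_+$ has the form required in (R1). Its mass is $-\frac1{2\pi i}\oint\y\,d\x=1$. If $G_A$ is its Stieltjes transform, then $Y+G_A$ has no jump across $I$. It is thus the derivative of a function $V^\circ$ holomorphic near $I$.

The pair $(\y(r/w),\x(r/w))$ is also admissible. It defines $J$, $X$, $G_B$ and $W^\circ$ in the same way.

\begin{lem}\label{cand}
There is a function $H^\circ$, holomorphic on $(\hat\C\setminus I)\times(\hat\C\setminus J)$ and continuous in $(\x,\y)$, such that $g_{H^\circ}=G_A$, $\tilde g_{H^\circ}=G_B$, and $\Ea(H^\circ)=0$ for the potentials $V^\circ,W^\circ$.
\end{lem}
\prf For $x\notin I$ and $y\notin J$, take $\varrho\le1$ close to $1$ with $y\notin\y(\{|w|=\varrho\})$. Put
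$$F^\circ(x,y)=\prod_{\substack{r<|w|<\varrho\\ \y(w)=y}}(x-\x(w))\cdot\exp\Big(\frac1{2\pi i}\oint_{|w|=\varrho}\log(x-\x)\,\frac{d\y}{y-\y}\Big).$$
The branch of the logarithm is irrelevant. By the residue theorem, so is $\varrho$. Hence $F^\circ$ is holomorphic.

For large $y$ the product is empty, and an integration by parts gives
$$\log F^\circ=\frac1{2\pi i}\oint_{|w|=1}\log(1-\y/y)\,d\log(x-\x)=-\frac{G_A(x)}y+O(y^{-2}).$$
For large $x$ and $y$ this integral is unchanged when the roles of $\x$ and $\y$ are exchanged by $w\mapsto r/w$. So the exchanged pair defines the same function.

For $y$ near $J$, multiplying $F^\circ$ by $x-X(y)$ adds to the product the solution of $\y(w)=y$ just inside $|w|=r$. The result is the same formula on a slightly larger annulus, so it is holomorphic across $J$. By symmetry, $(y-Y(x))F^\circ$ is holomorphic across $I$. Take $H^\circ=1-F^\circ$.\qed

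Conversely, suppose that $(V,W)$ satisfies (R1). Map $\overline\Za$ conformally onto a round annulus, with $C_A$ as the outer circle. We can arrange that complex conjugation becomes $w\mapsto\bar w$ and that the upper half corresponds to $\Im x<0<\Im y$. The coordinates $x,y$ then form an admissible pair, by Theorem \ref{annulus}. The strict inequalities on the real axis hold because $F_x,F_y\ne0$ on the real arcs, and because $y$, respectively $x$, is a local coordinate at the real points of $C_A$, respectively $C_B$. This pair gives back $\mu_A$ and $\mu_B$, and $V',W'$ near $I,J$. It also gives back $H$, by the remark after (\ref{loop}).

\begin{lem}\label{cont}
Let $(\x_s,\y_s)$, $s\in[0,1]$, be a continuous family of admissible pairs. Let $(V_s,W_s)$ be a continuous family of potentials, with a common lower bound, that agree up to constants with $(V_s^\circ,W^\circ_s)$ on uniform neighbourhoods of $I_s,J_s$. Let ${\cal S}$ be the set of $s$ for which the limit $H$ associated with $(V_s,W_s)$ is $H_s^\circ$. If ${\cal S}\neq\emptyset$ and {\rm (R2)} holds for each $s\in{\cal S}$, then ${\cal S}=[0,1]$.
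\end{lem}
\prf The set ${\cal S}$ is closed by Property \ref{first}. If $s_0\in{\cal S}$, then $(V_{s_0},W_{s_0})$ is regular. For $s$ near $s_0$, both $H_s^\circ$ and the true limit $H$ solve the equations $\Ea=0$ for $(V_s,W_s)$, and both are close to $H^\circ_{s_0}$. By (\ref{quad}) and Theorem \ref{stab}, in the form used in Section \ref{cum}, their difference $h$ satisfies $\|h\|_\s\le C\|h\|_\s^2$. So $h=0$, and ${\cal S}$ is open.\qed

\subsection{Expansion of the free energy}\label{free}

Let $(\x,\y)$ be admissible. Put
$$\x_s=(1-s)\x+s\Big(w+\frac1w\Big),\qquad\y_s=c_s\Big((1-s)\y+s\Big(\frac wr+\frac rw\Big)\Big),$$
where $c_s>0$ normalises the mass. These pairs are admissible. Choose the additive constants in $V^\circ_s,W_s^\circ$ smoothly in $s$.

Let $d_s$ be the distance to $I_s$. Let $\chi$ be smooth, with values in $[0,1]$, equal to $1$ on $[0,2\e]$ and to $0$ beyond $3\e$. Define
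$$V_s=\chi(d_s)V_s^\circ+\Lambda\,(d_s-\e)_+^4,$$
and define $W_s$ likewise. We choose $\e$ small and then $\Lambda$ large, both independently of $s$.

{\it (R2) holds for $s\in{\cal S}$.} Within $2\e$ of the edges we have $y_*=Y^\sharp>b_++2\e$ and $x_*=X^\sharp>a_++2\e$. There
$$\Phi(x,y)\ge\int_{a_+}^x(Y-Y^\sharp)+\int_{b_+}^y(X-X^\sharp),$$
where $Y,X$ are computed from $V^\circ_s,W_s^\circ$. This is positive off the corner. Elsewhere, the terms containing $\Lambda$ dominate the others, which are bounded below by $-C(1+x^2+y^2)$. The left edges are handled in the same way.

{\it The point $s=1$ lies in ${\cal S}$.} Here $c_1=r/(1-r^2)$, and up to constants $V_1^\circ=c_1x^2/(2r)$ and $W^\circ_1=y^2/(2c_1r)$. Under these quadratic potentials, $A$ and $B$ are GOE or GUE matrices. Their limiting laws are the semicircle laws on $[-2,2]$ and $[-2c_1,2c_1]$, which are the measures of $(\x_1,\y_1)$. Their spectra leave the $\e$-neighbourhoods of these intervals with exponentially small probability. For large $\Lambda$ we have $V_1\ge V_1^\circ$ and $W_1\ge W_1^\circ$, with equality on those neighbourhoods. So the two Gibbs measures are exponentially close in total variation, and the ratio of their partition functions is $1+O(e^{-cN})$. Since $\mu_A$ determines $H$, we get $1\in{\cal S}$.

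By Lemma \ref{cont}, every $(V_s,W_s)$ is regular.

\medskip
\noindent{\bf Proof of Theorem \ref{main}.3).} Start from the admissible pair of $(V,W)$, with $V_0^\circ=V$ and $W^\circ_0=W$. The pairs $(V,W)$ and $(V_0,W_0)$ are both regular, have the same supports, and agree near them. By Theorem \ref{conf}, the ratio of their partition functions is $1+O(e^{-cN})$. Next,
$$\frac d{ds}\log Z_N(V_s,W_s)=-\frac{\beta N}2\,\E\big[\Tr\partial_sV_s(A)+\Tr\partial_sW_s(B)\big].$$
The functions $\partial_sV_s,\partial_sW_s$ are analytic near the supports and have at most cubic growth. By Section \ref{cum} and compactness, the right side has an expansion that is uniform in $s$, and we integrate it over $[0,1]$. Finally, a Gaussian integration shows that $\log(Z_N(V_1^\circ,W_1^\circ)/Z^0_N)$ is a linear combination of $N^2$ and $(2/\beta-1)N$.\qed

\begin{pr}\label{crit}
A pair of potentials is regular if and only if it agrees near $I,J$, up to constants, with the functions $V^\circ,W^\circ$ of an admissible pair, and {\rm (R2)} holds when computed from $H^\circ$.
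\end{pr}
\prf Necessity was shown after Lemma \ref{cand}. For sufficiency, we have just seen that $(V_0,W_0)$ is regular with limit $H^\circ$. Interpolate linearly between $(V_0,W_0)$ and the given pair. For fixed $H^\circ$, the function $\Phi$ is affine in the potentials, so it stays positive. Apply Lemma \ref{cont}.\qed

\subsection{The quartic Ising model}

We prove Theorem \ref{quart}. For $0<\lambda<1$ and $\alpha>1+\lambda$, put
$$\x(z)=\gamma\Big(z+\frac\alpha z+\frac\lambda{z^3}\Big),\qquad\y(z)=\x(1/z),\qquad\gamma=(\alpha^2+3\lambda^2-1)^{-1/2}.$$
Then $\frac1{2\pi i}\oint\x\,d\y=1$. With $z=\sqrt u\,e^{i\theta}$ and $e=\lambda\sin3\theta/\sin\theta\in[-\lambda,3\lambda]$, we have
$$\frac{\Im\x}{\Im z}=\gamma\,\frac{u^2-\alpha u-e}{u^2},\qquad\frac{\Im\y}{\Im z}=\gamma\,\frac{eu^2+\alpha u-1}u .$$
The first numerator is negative at $u=1$, so it has a single root $u_\theta>1$, which is simple. The second numerator is positive at $u=1$, and equals $(1+e)(u_\theta^2-1)>0$ at $u_\theta$. It is increasing or concave, so it is positive in between. Using the symmetry $z\mapsto1/z$, we see that $(\x,\y)$ becomes admissible after a conformal map of the annulus $\{1/u_\theta\le u\le u_\theta\}$ onto a round one.

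The function $\x$ maps $\{u>u_\theta\}$ conformally onto $\C\setminus I$, and $Y(\x(z))=\y(z)$ there. So $Y+G_A$ is entire. Expanding at infinity, it equals $gx^3+mx$ with
$$g=\lambda(\alpha^2+3\lambda^2-1),\qquad m=\alpha(1-3\lambda).$$

We now check (R2). For $z>1$, $\y$ is increasing and $\y>\x$. Hence, for $x>a_+$, we have $Y(x)>x$ and $Y(x)>Y(a_+)\ge y_*(x)$. By (\ref{dPsi}) below, $\partial_x\Phi=Y(x)-\max(y,y_*(x))$. This is positive when $x>a_+$ and $x\ge y$, and the symmetric statement holds for $\partial_y\Phi$. Following the diagonal and then a parallel to an axis, we get $\Phi>0$. The potential is even, so Property \ref{crit} applies.

Finally fix $g$, so that $\alpha=(g/\lambda+1-3\lambda^2)^{1/2}$. The constraints on $(\lambda,\alpha)$ hold for $0<\lambda<\lambda_g$. On this interval $m$ is continuous. It tends to $+\infty$ at $0$ and to $m_c(g)$ at $\lambda_g$, so it takes every value above $m_c(g)$.\qed

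\section{Appendix: proof of Theorem \ref{conf}}

By reflection it suffices to treat the right edges, and by Lemma \ref{tail} we may work on $\K$. Put
$$\Psi(x,y)=\int_{a_+}^x(y_*(s)-G_A(s))ds+\int_{b_+}^y\big(\max(x,x_*(t))-G_B(t)\big)dt .$$
Since $x_*(t)\le x$ if and only if $y_*(x)\le t$, we have
\begin{equation}\label{dPsi}
\partial_x\Psi=\max(y,y_*(x))-G_A(x),\qquad\partial_y\Psi=\max(x,x_*(y))-G_B(y).
\end{equation}
With ${\cal U}_A(x)=V(x)-2\int\log|x-a|\,d\mu_A(a)$, and ${\cal U}_B$ defined likewise,
\begin{equation}\label{PhiPsi}
\Phi(x,y)={\cal U}_A(x)-{\cal U}_A(a_+)+{\cal U}_B(y)-{\cal U}_B(b_+)-\Psi(x,y).
\end{equation}

\subsection{The gradient of the spherical integral}

Fix $a,b$. Put $A=D_a$ and $B=UD_bU^*$, and let $\langle\cdot\rangle$ be the average over $U$ with the weight appearing in $I_N$. Then $\partial_{a_i}\log I_N=\frac{\beta N}2\langle B_{ii}\rangle$. When $A$ has rank one, the following inequality leads to the upper bound in the formula of Guionnet and Ma\"\i da \cite{GMa}.

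\begin{lem}\label{force}
Let $\Pi$ be a set of indices containing $i$, such that $a_j<a_i$ for all $j\notin\Pi$. Let $y>\max b_j$ and $S=S(y)$, and let $T$ be the inverse of the block $S_{\Pi\Pi}$. Then
$$\langle B_{ii}\rangle\le y-\frac1N\sum_{j\notin\Pi}\frac1{a_i-a_j}-\Big\langle T_{ii}\Big(1-\frac1N\sum_{j\notin\Pi}\frac{S_{jj}}{a_i-a_j}\Big)\Big\rangle .$$
\end{lem}
\prf For $j\notin\Pi$, let $\delta_j$ be the derivation given by $\delta_jB=[E_{ij},B]$ if $\beta=2$, and by $\delta_jB=[E_{ij}-E_{ji},B]$ if $\beta=1$. Here the $E_{ij}$ are the matrix units. Invariance of the Haar measure, complexified when $\beta=2$, gives
$$\langle\delta_jf+N(a_i-a_j)B_{ji}f\rangle=0 .$$
Apply this to $f_j=(TS_{\Pi j})_i$. The resolvent transforms like $B$, and $\delta_jT=-T(\delta_jS_{\Pi\Pi})T$. Therefore
$$\delta_jf_j=T_{ii}S_{jj}-1-T_{ii}\,S_{j\Pi}TS_{\Pi j}-1_{\beta=1}f_j^2\ \le\ T_{ii}S_{jj}-1,$$
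because $T$ is positive definite. Hence
$$\langle f_jB_{ji}\rangle\ge\frac{\langle1-T_{ii}S_{jj}\rangle}{N(a_i-a_j)}.$$
Since $SB=yS-1$, we have $\sum_{j\notin\Pi}f_jB_{ji}=y-T_{ii}-B_{ii}$. Summing over $j$ proves the lemma.\qed

\begin{lem}\label{good}
Let $\eta>0$. For all small $\delta>0$ there is a set ${\cal G}$ of spectra with $\P(\K\setminus{\cal G})\le e^{-cN^2}$ and the following properties. On ${\cal G}$, the spectral measures are $\delta$-close to $\mu_A,\mu_B$, and at most $\delta N$ eigenvalues lie outside $I_\eta,J_\eta$. If $(a,b)\in[-L,L]^{2N}$ differs from a point of ${\cal G}$ in at most $\delta N$ coordinates, then
\begin{equation}\label{grad}
\langle B_{ii}\rangle\le\max\big(y_*(a_i),\max_jb_j\big)-G_A(a_i)+2\eta\qquad\text{whenever }a_i\ge a_++\eta,
\end{equation}
and the symmetric bound holds for $\partial_{b_i}\log I_N$.
\end{lem}
\prf Apply Lemma \ref{force} with $\Pi=\{j:a_j>a_++\eta/2\}$ and $y=\max(y_*(a_i),\max_jb_j)+\eta$. Then $F(a_i,y)\ge0$ and $0<T_{ii}\le y+L$.

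Suppose that $\hat\mu_{AB}$ is within Wasserstein distance $2\delta_1$ of $\mu_{AB}$. The first normalised sum in Lemma \ref{force} is then at least $G_A(a_i)-o(1)$ as $\delta_1\to0$. The second is at most
$$\int\frac{d\hat\mu_{AB}(a,b)}{\max(a_i-a,\eta/2)\max(y-b,\eta)}\le H(a_i,y)+o(1)\le1+o(1).$$
These bounds are uniform, and both sums are always bounded. So, for small $\delta_1$, (\ref{grad}) holds as soon as this event has $\langle\cdot\rangle$-probability close to one.

By Property \ref{first} and Markov's inequality, there is $c_1>0$ with the following property. Outside a set of spectra of probability $e^{-c_1N^2}$, the $\langle\cdot\rangle$-probability that the distance exceeds $\delta_1$ is at most $e^{-c_1N^2}$. Changing $\delta N$ coordinates moves $\hat\mu_{AB}$ by at most $2L\delta$, and changes $\langle\cdot\rangle$ by a factor at most $e^{4L^2\delta N^2}$. So it suffices to take $\delta$ small compared with $\delta_1$ and $c_1$. The remaining properties of ${\cal G}$ come from Theorem \ref{ldp}.\qed

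\subsection{Moving the outliers back to the edges}

By (\ref{edges}) and (\ref{local}), there is $\e_1>0$ such that $y_*(a_++\e_1)>b_++\e_1$ and $x_*(b_++\e_1)>a_++\e_1$. We take $\e<\e_1$ small, then $\eta\ll\e$, and then $\delta$ small.

Let $(a,b)\in{\cal G}$. Let $x_1\ge\dots\ge x_n$ be the eigenvalues of $A$ above $a_++\e$. Let $y_1\ge\dots\ge y_{n'}$ be those of $B$ above $b_++\e$. Assume that $m=\max(n,n')\ge1$, and put $x_l=a_+$ for $l>n$ and $y_l=b_+$ for $l>n'$. By (R2), $\Phi(x_l,y_l)\ge c(\e)>0$ for $l\le m$.

For $l=1,\dots,m$ in turn, move the first $l$ pairs together from $(x_l,y_l)$ to $(x_{l+1},y_{l+1})$, first in $x$ and then in $y$. When they are at $(x,y)$, we have $\max_jb_j\le\max(y,b_++\e)$. So, for $x\ge a_++\eta$, (\ref{dPsi}) and (\ref{grad}) give, for each moving eigenvalue of $A$,
$$\langle B_{ii}\rangle\le\partial_x\Psi(x,y)+2\eta+\e\,1_{x>a_++\e_1}.$$
For $x<a_++\eta$ we use $\langle B_{ii}\rangle\le L$. The motion in $y$ is symmetric.

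The terms in $\e$ contribute at most $4L\e$ to a pair. They do so only if the pair started at distance at least $\e_1$ from the corner, where $\Phi$ is bounded below independently of $\e$. For small $\e$ they therefore contribute at most $\Phi(x_l,y_l)/2$. Let $(a^\circ,b^\circ)$ be the final configuration. Integrating along the path of each pair gives
\begin{equation}\label{move}
\log\frac{I_N(a,b)}{I_N(a^\circ,b^\circ)}\le\frac{\beta N}2\sum_{l\le m}\Big(\Psi(x_l,y_l)+\frac12\Phi(x_l,y_l)+C\eta\Big).
\end{equation}

Let $a',b'$ be the eigenvalues that were not moved. Below, $o(1)$ tends to zero as $\delta\to0$ and then $\eta\to0$. Since the spectral measure is $\delta$-close to $\mu_A$ and $n\le\delta N$,
$$\log\frac{|\Delta(a)|}{|\Delta(a')|}\le N\sum_{l\le n}\Big(\int\log|x_l-s|\,d\mu_A(s)+o(1)\Big).$$
Now put the $n$ outliers at independent uniform points $u_l\in[a_+,a_++\eta]$. The average of $\log|u_l-s|$ is a continuous function of $s$. So the average of $\log(|\Delta(u,a')|/|\Delta(a')|)$ is at least
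$$nN\Big(\int\log|a_+-s|\,d\mu_A(s)-o(1)\Big).$$
Do the same for $B$, with points $v_l$. Passing from $(a^\circ,b^\circ)$ to $(u,a',v,b')$ changes $\log I_N$ by at most $C\eta mN$. Jensen's inequality, (\ref{PhiPsi}) and (\ref{move}) now give
$$p(a,b)\le\eta^{-n-n'}\exp\Big\{-\frac{\beta N}2\sum_{l\le m}\Big(\frac12\Phi(x_l,y_l)-o(1)\Big)\Big\}\int p(u,a',v,b')\,du\,dv .$$
Integrate over all the variables and sum over the indices of the outliers. The probability of ${\cal G}$ with given $(n,n')$ is then at most $(2LN/\eta)^{n+n'}e^{-cN(n+n')}$. The sum over $n+n'\ge1$ is exponentially small.

For a nearby pair we keep the same $\Phi$ and ${\cal G}$. The bound on $\P(\K\setminus{\cal G})$ persists, by the comparison in the proof of Property \ref{first}. The change of potentials adds an arbitrarily small constant to $o(1)$. This proves the uniformity.\qed

\def\refname{BIBLIOGRAPHY}
\end{document}
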